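\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\sr}{\mathsf r}
\newcommand{\sA}{\mathsf A}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Gallery waves and ill-posedness for vacuum compressible Euler]{Gallery waves and sharp ill-posedness for the compressible Euler equations in a physical vacuum}
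\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the compressible Euler equations with a physical vacuum boundary, in any dimension $d\geq2$ and for any adiabatic exponent. Ifrim and Tataru proved local well-posedness in the weighted spaces $\mathbf H^{2k}$ for $2k>2k_0+1$, where $2k_0$ is the scaling exponent. We show that their theorem is optimal: for $2k_0<2k\leq 2k_0+1$, endpoint included, norm inflation occurs near every smooth state. For irrotational flows we prove norm inflation near every smooth state when $2k_0<2k<2k_0+\frac12$. The upper limit is the exponent at which Avadanei's gallery waves obstruct the Strichartz estimates for the linearized equation. To reach it, we construct gallery waves for the full nonlinear equations, and tune them so that they raise the frequency of a sound ray at each of its many reflections off the free boundary.
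\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study an isentropic gas surrounded by vacuum. The gas fills a bounded moving domain $\Omega_t\subset\R^d$, where its density $\rho$ and velocity $v$ solve
\begin{equation}\label{raw}
\begin{cases}
\rho_t+\nabla\cdot(\rho v)=0,\\
\rho(v_t+(v\cdot\nabla)v)+\nabla\rho^{\kappa+1}=0,
\end{cases}\qquad\kappa>0.
\end{equation}
The density vanishes on $\partial\Omega_t$. We work in the \emph{physical vacuum} regime, in which the square of the sound speed is comparable to the distance to the boundary.

How much regularity does this problem require? Ifrim and Tataru \cite{IT} proved that it is well-posed for data more than one derivative above scaling. Avadanei \cite{Av1,Av2} examined whether dispersion can lower this threshold for irrotational flows. He found that the linearized equation has \emph{gallery waves}, which are concentrated at the boundary and rule out the relevant Strichartz estimate up to half a derivative above scaling. The failure of a linear estimate need not reflect any instability of the nonlinear flow, and \cite{Av1} asks whether such waves exist for the full equations, how long they persist, and whether they destabilize stationary solutions.

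Here we prove that both exponents are obstructions for the nonlinear flow: the first for general data, and the second for irrotational data.

\subsection{The good variables}
Following \cite{IT}, put $r=\frac{\kappa+1}{\kappa}\rho^\kappa$ and $D_t=\partial_t+v\cdot\nabla$. Then \eqref{raw} reads
\begin{equation}\label{Euler}
D_tr+\kappa r\nabla\cdot v=0,\qquad D_tv+\nabla r=0.
\end{equation}
A \emph{smooth state} is a pair $U=(r,v)\in C^\infty(\overline\Omega)$, where $\Omega$ is a bounded connected smooth domain, $r>0$ in $\Omega$, and $r=0$, $\nabla r\neq0$ on $\partial\Omega$. We always extend a smooth state or solution smoothly to $\R^d$, with $r<0$ outside $\overline\Omega$.

The linearization of \eqref{Euler} is
\begin{equation}\label{lin}
D_ts+w\cdot\nabla r+\kappa r\nabla\cdot w+\kappa s\nabla\cdot v=0,\qquad D_tw+(w\cdot\nabla)v+\nabla s=0.
\end{equation}
If $v$ is irrotational, then $(s,w)=(-D_t\psi,\nabla\psi)$ solves \eqref{lin} whenever $\psi$ solves the acoustic wave equation
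\begin{equation}\label{P}
\cP\psi:=D_t^2\psi+\kappa(\nabla\cdot v)D_t\psi-\kappa r\Delta\psi-\nabla r\cdot\nabla\psi=0.
\end{equation}

\subsection{Function spaces and energies}
Let $\alpha=\frac1\kappa-1$. For $V=(s,w)$ and integers $k\ge0$, the norms of \cite{IT} are
\[
\|V\|_{\cH}^2=\int_\Omega r^\alpha(s^2+\kappa r|w|^2)\,dx,\qquad
\|V\|_{\cH^{2k}}^2=\sum_{0\leq a\leq k}\ \sum_{|\beta|\leq k+a}\|r^a\partial^\beta V\|_\cH^2 .
\]
For other $k$ they are defined by interpolation. The scaling $(r,v)\mapsto(\lambda^{-2}r,\lambda^{-1}v)(\lambda t,\lambda^2x)$ singles out the exponent
\[
2k_0=d+1+\tfrac1\kappa=d+\alpha+2 .
\]
For $k>k_0$, the phase space $\mathbf H^{2k}$ consists of the states whose $\cH^{2k}$ norm is finite. As a control parameter we use
\[
B(r,v)=\|\nabla r\|_{\dot C^{1/2}}+\|\nabla v\|_{L^\infty},
\]
which dominates the parameter $B$ of \cite{IT}.

\begin{theorem}[Ifrim--Tataru \cite{IT}]\label{t:IT}
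The system \eqref{Euler} is locally well-posed in $\mathbf H^{2k}$ if $2k>2k_0+1$.
\end{theorem}

\subsection{Main results}
\begin{definition}
Let $U_0$ be a smooth state. We say that \emph{norm inflation in $\mathbf H^{2k}$ occurs at $U_0$} if there are times $t_n\to0$ and smooth solutions $U_n$ of \eqref{Euler} on $[0,t_n]$ such that
\[
\|U_n(0)-U_0\|_{\cH^{2k}}\to0,\qquad \|U_n(t_n)\|_{\cH^{2k}}\to\infty .
\]
Both norms are computed with the domain and the weight of $U_n$.
\end{definition}

Our first result concerns general flows.

\begin{theorem}\label{t:rot}
Let $d\geq2$, $\kappa>0$ and $2k_0<2k\leq2k_0+1$. Then norm inflation in $\mathbf H^{2k}$ occurs at every smooth state.
\end{theorem}

Norm inflation is incompatible with continuous dependence on the data. Together with Theorem \ref{t:IT}, this determines the range of well-posedness.

\begin{corollary}
Let $d\geq2$, $\kappa>0$ and $k>k_0$. The system \eqref{Euler} is locally well-posed in $\mathbf H^{2k}$ if and only if $2k>2k_0+1$.
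\end{corollary}

The solutions in Theorem \ref{t:rot} carry vorticity. Our second result shows that sound waves alone cause ill-posedness above scaling.

\begin{theorem}\label{t:irr}
Let $d\geq2$, $\kappa>0$ and $2k_0<2k<2k_0+\frac12$. Then norm inflation in $\mathbf H^{2k}$ occurs at every smooth irrotational state, along a sequence of irrotational solutions.
\end{theorem}

\begin{remark}
By \cite{Av1,Av2}, the $L^2_tL^\infty_x$ estimate for $\nabla^2\psi$ fails for $2k<2k_0+\frac12$. For $d\geq4$ it holds above this exponent on the model backgrounds treated there. Theorem \ref{t:irr} shows that no other method can give well-posedness between scaling and this Strichartz threshold. We make no claim about irrotational flows with $2k_0+\frac12\leq2k\leq2k_0+1$, or about $d=1$.
\end{remark}

\begin{remark}
In both theorems $U_n$ stays as close as we wish, in $C^1\times C^{1/2}$, to a smooth solution. In particular, the physical vacuum condition does not degenerate, and no shock forms.
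\end{remark}

\subsection{A heuristic description of the instability}
Both proofs have two stages. We first build a smooth solution which starts near $U_0$ and multiplies certain frequencies by a large factor. We then add a small packet of far higher frequency, whose norm grows accordingly.

Consider the irrotational case. Over the background $r=x_d$, a sound ray of depth $\lambda^{-2}$ is a cycloid which hits the boundary about $\lambda$ times per unit time. A gallery wave of wavelength $\lambda^{-2}$ and slope $\eps$ changes the frequency of the ray by a factor $1+O(\eps)$ at each bounce. If these changes all have the same sign, then $K/\eps$ bounces multiply the frequency by about $e^K$. There is time for this as soon as $\eps\gg\lambda^{-1}$. The gallery wave only has to be present along the path of the ray, which is $K/\eps$ wavelengths long. Its $\cH^{2k}$ norm is then about $\lambda^{2k-2k_0}\eps^{1/2}$, and this can be small exactly when $2k<2k_0+\frac12$.

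A single wave train does not suffice, because the ray leaves resonance as its frequency changes. We use two trains, whose amplitudes and phases are chosen so that the ray gains energy while keeping its shape.

With vorticity, frequencies can be raised by the flow map itself. A vortex at a small scale next to the boundary, with velocity gradient $a$, has $\cH^{2k_0+1}$ norm about $a$. If $J$ such vortices are nested around one boundary point, the strain there is $aJ$, while the norm is only $a\sqrt J$.

\subsection{Further historical comments}
Local well-posedness in a physical vacuum was first proved at high regularity in Lagrangian coordinates, by Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. The Eulerian theory of \cite{IT} has been extended to relativistic gases \cite{DIT} and to variable entropy \cite{LL}. Gallery waves as an obstruction to Strichartz estimates go back to Ivanovici \cite{Iv}. For the present problem they were constructed on the model background in \cite{Av1}, and on general irrotational backgrounds in \cite{Av2}; both papers treat the linearized equation. We know of no earlier nonlinear ill-posedness result in the spaces $\mathbf H^{2k}$ above scaling.

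Without a boundary, the well-posedness theorem of Smith--Tataru \cite{ST} is matched in three dimensions by Lindblad's counterexample \cite{Li}, and An--Chen--Yin \cite{ACY} obtained such counterexamples for compressible Euler. These rest on shock formation in the interior, at regularities well below $2k_0$. The strategy of deducing borderline norm inflation from large Lagrangian deformation is due to Bourgain--Li \cite{BL}; see also Elgindi--Jeong \cite{EJ}. We follow this strategy for Theorem \ref{t:rot}, and use the short wave ansatz of \cite{FV,LH} in its last step.

Energy growth caused by parametric resonance is known for linear wave equations with prescribed time-periodic obstacles or coefficients \cite{PR,CR}. In Theorem \ref{t:irr} the coefficients must instead come from a solution of \eqref{Euler} with small data. We also borrow the relative entropy method, used for this problem in \cite{LXZ}; commutation with a module of operators which vanish on a ray, in the spirit of \cite{HMV}; and the improvement of Sobolev embeddings by randomization, as in \cite{BLe}.

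\subsection{An outline of the paper}
Section \ref{s:approx} reduces both theorems to perturbations of the model background, and shows when an approximate solution lies close to an exact one. In Section \ref{s:gallery} we construct the nonlinear gallery waves. In Section \ref{s:rays} we find a ray whose frequency they amplify, and in Section \ref{s:sound} we place a sound wave on that ray. Section \ref{s:vortex} contains the nested vortices. The two theorems are proved in Section \ref{s:proofs}.

\section{Approximate solutions and the model background}\label{s:approx}

We work in an accelerated frame, replacing $x$ by $x+\frac12t^2e_d$ and $v$ by $v+te_d$. This changes the norms by a bounded amount, leaves \eqref{lin} unchanged, and turns \eqref{Euler} into
\begin{equation}\label{Eg}
D_tr+\kappa r\nabla\cdot v=0,\qquad D_tv+\nabla r=e_d .
\end{equation}
The model background $(x_d,0)$ is a solution of \eqref{Eg}. We write $x=(x',x_d)$ and $x'=(x_1,x'')$.

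\subsection{Controlled states}
Fix a smooth reference solution $\bar U$ on $[0,T_0]$, with $T_0\leq1$. A state is \emph{controlled} at time $t$ if, on its own domain, it lies within $\delta_0$ of $\bar U(t)$ in $C^1\times C^{1/2}$. Here $\delta_0>0$ is small and depends on $\bar U$. The scale invariant parameter $A$ of \cite{IT} is then small on boundary balls of a fixed size, so the results of that paper take the following form.

\begin{theorem}[{\cite[Theorems 2--4]{IT}}]\label{t:energy}
A smooth state generates a smooth solution for a short time. If a smooth solution $U$ is controlled on $[0,T)$, with $T\leq T_0$, then for each integer $N\geq0$
\[
\|U(t)\|_{\cH^{2N}}\leq C\exp\Big(C\int_0^tB(U)\,dt'\Big)\|U(0)\|_{\cH^{2N}},\qquad C=C(\bar U,N).
\]
If in addition $B(U)\in L^1(0,T)$, then $U$ continues smoothly past $T$.
\end{theorem}

From now on $N$ is a large integer, and we put
\[
\gamma=\frac{k_0+3}{N}\leq\frac14,\qquad \|V\|_\lambda=\|V\|_\cH+\lambda^{-2N}\|V\|_{\cH^{2N}}\quad(\lambda\geq1).
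\]

\begin{lemma}\label{l:spaces}
The following bounds hold uniformly over controlled states.

\textup{(a)} If $0<m<2N$ and $\lambda_{j+1}\geq2\lambda_j$, then $\|\sum_jV_j\|_{\cH^m}^2\lesssim\sum_j\lambda_j^{2m}\|V_j\|_{\lambda_j}^2$.

\textup{(b)} For $V=(s,w)$ and $0\leq j\leq3$,
\[
\lambda^{2-2j}\|\nabla^js\|_{L^\infty}+\lambda^{1-2j}\|\nabla^jw\|_{L^\infty}\lesssim\lambda^{2k_0}\|V\|_\lambda,\qquad\|w\|_{L^2(r^\alpha)}\lesssim\lambda\|V\|_\lambda .
\]

\textup{(c)} Let $\chi$ be a cutoff, with $|\chi|\leq1$, supported where $r_*/2\leq r\leq2r_*$. Let $\Pi_\mu$ be the Fourier projection to $|\xi|\geq\mu$. For $\mu\geq\mu(\chi,r_*)$, with a constant independent of $\chi$ and $r_*$,
\[
r_*^{k+\alpha/2}\|\Pi_\mu(\chi s)\|_{\dot H^{2k}}+r_*^{k+(\alpha+1)/2}\|\Pi_\mu(\chi w)\|_{\dot H^{2k}}\lesssim\|V\|_{\cH^{2k}} .
\]
\end{lemma}

\begin{proof}
The spaces $\cH^m$ form a Hilbert interpolation scale \cite[\S2]{IT}, and (a) is the $J$-method.

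For (b), first take a point where $r\geq\lambda^{-2}$. Sobolev's inequality on a ball of radius $c\lambda^{-1}r^{1/2}$, with top order term $r^N\nabla^{2N}s$, gives $|\nabla^js|\lesssim(\lambda r^{-1/2})^{j+d/2}r^{-\alpha/2}\|V\|_\lambda$. Since $d\geq2$ and $\alpha>-1$, the right side is largest at $r=\lambda^{-2}$, where it is the claimed bound. Where $r\leq\lambda^{-2}$, use Sobolev's integral representation on an interior cone of height $\lambda^{-2}$, with top order term $\nabla^Ns$. The proof for $w$ is the same with $\alpha+1$ in place of $\alpha$. The last bound is immediate on $\{r\geq\lambda^{-2}\}$, and follows from $N$ applications of Hardy's inequality on the remaining layer.

For integer $k$, (c) follows from the Leibniz rule. Terms in which a derivative falls on $\chi$ are bounded in $H^1$, so $\Pi_\mu$ makes them $O(\mu^{-1})$. The general case follows by interpolation.
\end{proof}

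\subsection{Reduction to the model background}

\begin{lemma}\label{l:speed}
Two smooth solutions which coincide at $t=0$ in a ball $|x-x_0|<R$ coincide in $|x-x_0|<R-Ct$. The constant $C$ depends only on $\kappa$ and on their local sup norms.
\end{lemma}

\begin{proof}
Call the solutions $(r,v)$ and $(\tilde r,\tilde v)$. In this proof we extend $r$ by zero and $(\tilde r,\tilde v)$ smoothly. The extension solves \eqref{Eg} up to errors $(E_1,E_2)=O(\tilde r_-)$. Put $s=r-\tilde r$, $w=v-\tilde v$, $\varrho(y)=y_+^{1/\kappa}$, $\varrho=\varrho(r)$, and
\[
Q=\int_{\tilde r}^r(\varrho(r)-\varrho(y))\,dy,\qquad e=Q+\tfrac12\varrho|w|^2 .
\]
Then $Q\geq\varrho\,\tilde r_-$ and $Q\gtrsim\varrho s^2$. A direct computation gives
\[
\partial_te+\nabla\cdot\big(Q\tilde v+\tfrac12\varrho|w|^2v+\varrho sw\big)=-\kappa Q\,\nabla\cdot\tilde v-\varrho\,w\cdot(w\cdot\nabla)\tilde v-\varrho(E_1+w\cdot E_2).
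\]
The flux is bounded by $Ce$, and the right side is $O(e)$. Integrating over the cone gives $e=0$ there.
\end{proof}

Let $U_0$ be a smooth state. The equations \eqref{Euler} are invariant under rigid motions, Galilean boosts and the map $(r,v)\mapsto(\mu^2r,\mu v)(\mu t,x)$. We may therefore assume that $0\in\partial\Omega$, $v_0(0)=0$ and $\nabla r_0(0)=e_d$.

\begin{lemma}\label{l:flat}
There are smooth states $\bar U_0$, equal to $(x_d,0)$ near the origin, for which $\|\bar U_0-U_0\|_{\cH^{2k_0+1}}$ is arbitrarily small. This holds for the weight $\bar r_0$ and for all weights sufficiently close to it in $C^1$. If $U_0$ is irrotational, then so is $\bar U_0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a bump function equal to $1$ near $0$. Put $\chi_j=\chi(\lambda_j^2x)$, where $\lambda_j=2^j\lambda_0$ and $\lambda_0$ is large. Let $V_j=\chi_j(r_0-x_d,v_0)$. In the irrotational case replace the second component by $\nabla(\chi_j\phi_0)$, where $\phi_0=O(|x|^2)$ is a local potential. By scaling, $\|V_j\|_{\lambda_j}\lesssim\lambda_j^{-2k_0-1}$. Take $\bar U_0=U_0-J^{-1}\sum_{j=1}^JV_j$. Then $\bar r_0-r_0=O(\lambda_0^{-2})$ in $C^1$, and Lemma \ref{l:spaces}(a) bounds $\|\bar U_0-U_0\|_{\cH^{2k_0+1}}$ by $CJ^{-1/2}$.
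\end{proof}

From now on, the reference solution $\bar U$ has such data $\bar U_0$. By Lemma \ref{l:speed}, after decreasing $T_0$ there is $R_0>0$ with the following two properties on $[0,T_0]$. First, $\bar U=(x_d,0)$ for $|x|<2R_0$. Second, if the data of a controlled solution are invariant in $|x|<2R_0$ under an orthogonal map of $x'$, then the solution is invariant in $|x|<R_0$.

\subsection{A stability lemma}
Let $U^a=(r^a,v^a)$ be of class $C^{2N}$ for $0\le t\le T\leq T_0$, and let $E=(E_1,E_2)$ be its residual in \eqref{Eg}. Given $\lambda$, a \emph{nearby weight} is a defining function $r$ of a domain on which $|r-r^a|\leq\lambda^{-3}$ and $|\nabla(r-r^a)|\leq\lambda^{-1}$. In the hypotheses below, each norm stands for its supremum over nearby weights.

\begin{lemma}\label{l:stab}
For each $b>0$ there are $c,C>0$, depending only on $\bar U$, $N$ and $b$, such that the following holds for $\lambda\geq C$ and $\eta\leq1\leq M$. Assume that $U^a(0)$ is a smooth state, that $U^a$ is within $\delta_0/2$ of $\bar U$ in $C^1\times C^{1/2}$, and that
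\[
\int_0^TB(U^a)\,dt\leq b,\qquad\|U^a(t)\|_{\cH^{2N}}\leq M\lambda^{2N-2k_0-1},\qquad\int_0^T\|E\|_\cH\,dt\leq\eta\lambda^{-2k_0-1}.
\]
If $\eta_*:=\eta(M/\eta)^\gamma\leq c$, then the solution $U$ with data $U^a(0)$ is smooth and controlled on $[0,T]$. Moreover, $V=(s,w)=U-U^a$ satisfies
\begin{equation}\label{stab}
\lambda^{2k_0+1-m}\|V\|_{\cH^m}+B(V)+\sum_{j\leq3}\big(\lambda^{3-2j}\|\nabla^js\|_{L^\infty}+\lambda^{2-2j}\|\nabla^jw\|_{L^\infty}\big)\leq C\eta_*
\end{equation}
for $0\leq m\leq2k_0+1$.
\end{lemma}

\begin{proof}
We use a continuity argument. Suppose that on some initial interval $U$ is controlled, $r$ is a nearby weight, $\int B(U)\,dt\leq b+1$, and $\|V\|_\cH\leq C_1\eta\lambda^{-2k_0-1}$.

Theorem \ref{t:energy} gives $\|V\|_{\cH^{2N}}\lesssim M\lambda^{2N-2k_0-1}$. Hence $\|V\|_{\lambda'}\lesssim\eta\lambda^{-2k_0-1}$ for $\lambda'=\lambda(M/\eta)^{1/2N}$. Lemma \ref{l:spaces}, applied with $\lambda'$, now yields \eqref{stab}; the $\dot C^{1/2}$ norm is estimated by interpolation. It also yields
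\[
\|w\cdot\nabla s\|_{L^2(r^\alpha)}\leq C\eta_*\,\eta\lambda^{-2k_0-1}.
\]
On the domain of $U$, and with its material derivative,
\begin{align*}
D_ts+w\cdot\nabla r+\kappa r\nabla\cdot w&=-\kappa s\nabla\cdot v^a+w\cdot\nabla s-E_1,\\
D_tw+\nabla s&=-(w\cdot\nabla)v^a-E_2 .
\end{align*}
Pair these equations with $r^\alpha s$ and $\kappa r^{\alpha+1}w$. Since $\kappa(\alpha+1)=1$, the spatial terms on the left add up to $\kappa\nabla\cdot(r^{\alpha+1}sw)$, whose integral is zero. Thus
\[
\frac d{dt}\|V\|_\cH\lesssim\big(B(U)+B(U^a)\big)\|V\|_\cH+\|E\|_\cH+\|w\cdot\nabla s\|_{L^2(r^\alpha)} .
\]
Choose $C_1$ large in terms of $b$, and then $c$ small. Gronwall's inequality and \eqref{stab} improve all four assumptions, and Theorem \ref{t:energy} continues the solution up to time $T$.
\end{proof}

Below, $U^a$ is always a perturbation of a fixed smooth solution. Away from the region where that solution is exactly $(x_d,0)$, the nearby domains exceed its domain by $O(\lambda^{-3})$. Its extension solves \eqref{Eg} to infinite order at the boundary. So the extension contributes $O(\lambda^{-\infty})$ to the residual, and we shall not mention this term again.

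\section{Nonlinear gallery waves}\label{s:gallery}

We describe the waves in rescaled variables. The pair
\begin{equation}\label{pot}
r=x_d-\phi_t-\tfrac12|\nabla\phi|^2,\qquad v=\nabla\phi
\end{equation}
always solves the second equation in \eqref{Eg}. Up to sign, its residual in the first equation is
\begin{equation}\label{res}
\Box\phi+\partial_t|\nabla\phi|^2+\kappa\phi_t\Delta\phi+\tfrac12\nabla\phi\cdot\nabla|\nabla\phi|^2+\tfrac\kappa2|\nabla\phi|^2\Delta\phi,
\end{equation}
where $\Box=\partial_t^2-\kappa x_d\Delta-\partial_d$. The lowest gallery modes of \cite{Av1} are
\[
e_l(t,x)=e^{il\cdot x'-|l|x_d-i|l|^{1/2}t},\qquad l=(l_1,l'')\in\R^{d-1}.
\]
They satisfy $\Box e_l=\Delta e_l=0$ and $\partial_t^2e_l=\partial_de_l$.

Let $\nu=\sqrt{\kappa/2}$. Given integers $m_1,m_2\geq1$, define $\omega_1,\omega_2>0$ by
\begin{equation}\label{reson}
\nu\omega_j^2-\omega_j=m_j\nu .
\end{equation}
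Note that $\nu\omega_j>1$. We take $m_1=1$, and $m_2>1$ so large that
\begin{equation}\label{nonres}
1<\frac{(\omega_1+\omega_2)^2}{\omega_1^2+\omega_2^2}<1+2\kappa .
\end{equation}
For a small fixed $\delta>0$ and for $\eps\to0$, let
\[
S_j=\big\{l:\ l_1>0,\ |l''|\leq\eps^\delta,\ \big|\nu l_1-|l|^{1/2}-m_j\nu\big|\leq\eps^{1+\delta}\big\}.
\]
This set lies within $O(\eps^\delta)$ of $(\omega_j^2,0)$. Since $\nu-\frac1{2\omega_j}>0$, its measure is comparable to $\eps^{1+(d-1)\delta}$. Put
\[
\Psi=\eps\re\sum_{j=1}^2\frac{c_j}{|S_j|}\int_{S_j}e_l\,dl,\qquad\phi_1=\partial_t\Psi .
\]
The complex numbers $c_j$ depend only on $\kappa$, and will be chosen in Section \ref{s:rays}. The Fourier density of $\phi_1$ is $O(\eps)$ in $L^1$ and $O(\sA)$ in $L^2$, where
\[
\sA=\eps^{\frac12-\frac{(d-1)\delta}2}.
\]

\subsection{The quadratic correction}
\begin{lemma}\label{l:corr}
There is a real function $\phi_2$, even in $x''$, with the following properties on $\{x_d>-1\}$, uniformly in $t$. If $\partial^\beta$ is a space-time derivative containing at least $a\geq0$ spatial derivatives, then
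\begin{equation}\label{phib}
\|\partial^\beta\phi_i\|_{L^\infty}\lesssim\eps^i,\qquad\|\langle x_d\rangle^{a+\alpha/2}\partial^\beta\phi_i\|_{L^2}\lesssim\eps^{i-1}\sA,\qquad i=1,2.
\end{equation}
Moreover, $\Box\phi_2+\partial_t|\nabla\phi_1|^2$ and its derivatives are $O(\eps^2\sA)$ in $L^2(\langle x_d\rangle^\alpha)$.
\end{lemma}

\begin{proof}
The bounds for $\phi_1$ follow from Plancherel's theorem. For $l,l'\in S_1\cup S_2$ we have
\[
\nabla e_l\cdot\nabla\bar e_{l'}=(|l||l'|+l\cdot l')e_l\bar e_{l'},\qquad\nabla e_l\cdot\nabla e_{l'}=q\,e_le_{l'},\qquad q:=|l||l'|-l\cdot l'.
\]
Each product of modes has the form $e^{i\xi\cdot x'-i\tau t-\varkappa x_d}$, where
\[
\xi=l\mp l',\qquad\tau=|l|^{1/2}\mp|l'|^{1/2},\qquad\varkappa=|l|+|l'| .
\]
We therefore solve
\[
(\cL_\xi-\tau^2)f=e^{-\varkappa x_d},\qquad\cL_\xi=-\kappa x_d\partial_d^2-\partial_d+\kappa x_d|\xi|^2 .
\]
The profile that enters $\phi_2$ is a bounded multiple of $F=\tau f$ for differences, and of $F=qf$ for sums. It suffices to prove, uniformly in $l,l'$, that
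\begin{equation}\label{prof}
|\xi|^i\|F^{(j)}\|_{L^\infty(-1,\infty)}+|\xi|^i\|\langle x_d\rangle^{a+\alpha/2}F^{(j)}\|_{L^2(-1,\infty)}\lesssim1,\qquad0\leq a\leq i+j .
\end{equation}
Indeed, \eqref{phib} then follows from Plancherel's theorem, Minkowski's inequality and $L^1*L^2\subset L^2$.

\emph{Differences.} Here $|\tau|\lesssim|\xi|$, $\tau^2\leq(1-c)|\xi|$ and $\varkappa-|\xi|\gtrsim1$. Put
\[
a_\pm=\frac{1\pm\tau^2/|\xi|}{2\kappa}\gtrsim1,\qquad\Phi(p)=(p-|\xi|)^{a_-}(p+|\xi|)^{a_+}.
\]
Then $\kappa(p^2-|\xi|^2)\Phi'=(p-\tau^2)\Phi$, while
\[
(\cL_\xi-\tau^2)e^{-px_d}=\big[\kappa(p^2-|\xi|^2)\partial_p+p-\tau^2\big]e^{-px_d}.
\]
Hence a solution is
\[
f=\frac1{\kappa\Phi(\varkappa)}\int_{|\xi|}^\varkappa\frac{\Phi(p)}{p^2-|\xi|^2}\,e^{-px_d}\,dp .
\]
For $|\xi|\leq p\lesssim1$, the left side of \eqref{prof} with $F=e^{-px_d}$ is $O(p^{-1/2\kappa})$. Since $a_++a_-=1/\kappa$, splitting the integral at $p=2|\xi|$ gives
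\[
|\xi|\int_{|\xi|}^\varkappa(p-|\xi|)^{a_--1}p^{a_+-1}p^{-1/2\kappa}\,dp\lesssim|\xi|^{1/2\kappa}+\int_0^\varkappa p^{1/2\kappa-1}\,dp\lesssim1 .
\]
This proves \eqref{prof}.

\emph{Sums.} Here $|\xi|\approx1$ and $\varkappa-|\xi|\approx q\lesssim\eps^{2\delta}$. We make no correction for pairs with $q<\eps$. These pairs produce the $O(\eps^2\sA)$ error in the statement.

Let $q\geq\eps$. The function $e^{-|\xi|x_d}L_n^\alpha(2|\xi|x_d)$ is an eigenfunction of $\cL_\xi$ with eigenvalue $(1+2\kappa n)|\xi|$. By the generating function of the Laguerre polynomials, a solution is
\[
f=(1-z)^{\alpha+1}\sum_{n\geq0}\frac{z^n\,e^{-|\xi|x_d}L_n^\alpha(2|\xi|x_d)}{(1+2\kappa n)|\xi|-\tau^2},\qquad z=\frac{\varkappa-|\xi|}{\varkappa+|\xi|}.
\]
Cauchy's formula for the generating function gives $|L_n^\alpha(y)|\lesssim4^ne^{|y|/3}$ for complex $y$. As $z$ is small, \eqref{prof} follows once all the denominators are $\gtrsim q$ in absolute value.

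If $l,l'$ lie in different sets $S_j$, the denominators are $\gtrsim1$ by \eqref{nonres}. If they lie in the same set, then $\tau^2/|\xi|=2+o(1)$, so the only case to check is $1+2\kappa n=2$. In that case
\[
\tau^2-2|\xi|=2(\varkappa-|\xi|)-(|l|^{1/2}-|l'|^{1/2})^2 .
\]
Write the condition defining $S_j$ in polar coordinates. The directions of $l$ and $l'$ are within $O(\eps^\delta)$ of $e_1$, and the angle between them is comparable to $q^{1/2}$. Therefore $||l|-|l'||\lesssim\eps^\delta q^{1/2}+\eps$. The last square is thus $o(q)$, and $\tau^2-2|\xi|\approx q$.
\end{proof}

\subsection{The exact solution}
\begin{proposition}\label{p:gallery}
Let $\bar U$ be irrotational, let $2k_0<2k<2k_0+\frac12$, and fix $\delta$ small in terms of $d$ and $k-k_0$. Given $K\geq1$, let $T$ be the least multiple of $2\pi/\nu$ above $K/\eps$, and let $\lambda=\eps^{-1-\delta}$. For small $\eps$ there is a smooth irrotational solution $U$ on $[0,T/\lambda]$ with the following properties.

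\textup{(a)} As $\eps\to0$, we have $\|U(0)-\bar U_0\|_{\cH^{2k}}\to0$, and $U-\bar U\to0$ in $C^1\times C^{1/2}$ uniformly in time.

\textup{(b)} The rescaled solution $(\lambda^2r,\lambda v)(t/\lambda,x/\lambda^2)$ is invariant under $x''\mapsto-x''$ for $|x|<R_0\lambda^2$ and $0\leq t\leq T$. In that region it equals
\[
(x_d-\partial_d\Psi,\ \nabla\partial_t\Psi)+O_{C^3_x}(\eps^{4/3}).
\]
\end{proposition}

\begin{proof}
Let $\chi=\chi(x/\lambda^2)$ be a radial cutoff, equal to $1$ for $|x|\leq R_0\lambda^2$ and supported in $|x|<2R_0\lambda^2$. Define $U^a$ by \eqref{pot} with $\phi=\chi\phi_1+\chi^2\phi_2$, scale it back, and continue it by $\bar U$.

We estimate \eqref{res}. Since $\Delta\phi_1=\Box\phi_1=0$, the quadratic terms cancel up to the error in Lemma \ref{l:corr}. The cubic and higher order terms are $O(\eps^2\sA)$ in $L^2(\langle x_d\rangle^\alpha)$ by \eqref{phib}. The commutator of $\Box$ with the cutoff is bounded by $\lambda^{-2}(\langle x_d\rangle|\nabla\phi_i|+|\phi_i|)$, and every other term containing $\nabla\chi$ also gains $\lambda^{-2}\leq\eps^2$. So the residual is $O(\eps^2\sA)$ in $L^2(\langle x_d\rangle^\alpha)$, and the same holds for its $x_d$ derivative.

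A nearby weight is comparable to $x_d$ for $x_d>1$. On the layer $|x_d|\le1$, its power $r^\alpha$ is integrable in $x_d$, uniformly in $x'$. By the Sobolev inequality in $x_d$, the above bounds therefore hold for every nearby weight.

Scaling back multiplies the $\cH$ norm of a perturbation, and the $L^1_t\cH$ norm of a residual, by $\lambda^{-2k_0}$. We obtain
\[
\|U^a-\bar U\|_\lambda\lesssim\lambda^{-2k_0}\sA,\qquad\int\|E\|_\cH\,dt\lesssim K\eps\sA\lambda^{-2k_0},\qquad\int B(U^a)\,dt\lesssim K,
\]
and $U^a-\bar U=O(\eps)$ in $C^1\times C^{1/2}$. Lemma \ref{l:stab} applies with
\[
M\approx\lambda\sA,\qquad\eta\approx K\eps^{\frac12-\frac{(d+1)\delta}2},\qquad M/\eta\lesssim\eps^{-1}.
\]
If $\frac{(d+1)\delta}2+\gamma<\frac16$, then $\eta_*\leq\eps^{1/3}$ for small $\eps$. By \eqref{stab}, the rescaled error is $O(\lambda^{-1}\eta_*)=O(\eps^{4/3})$ in $C^3_x$. The symmetry follows from the choice of $R_0$, and this proves (b).

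Finally, Lemma \ref{l:spaces}(a) gives
\[
\|U(0)-\bar U_0\|_{\cH^{2k}}\lesssim\lambda^{2k-2k_0}\sA=\eps^{\frac12-\frac{(d-1)\delta}2-(1+\delta)(2k-2k_0)} .
\]
This tends to zero for small $\delta$, because $2k-2k_0<\frac12$.
\end{proof}

\section{The acoustic Hamiltonian and its bicharacteristics}\label{s:rays}

Let $U$ be a smooth solution. Near a boundary point we use smooth time dependent coordinates $y$ with $y_d=r$. The vector fields tangent to the boundary are spanned by
\[
Z_0=D_t,\qquad Z_j=\partial_{y_j}\quad(1\leq j<d),\qquad Z_d=y_d\partial_{y_d}.
\]

\begin{definition}
A \emph{reflected ray} on $[0,T]$ is a smooth curve $(y(t),\zeta_0(t),\dots,\zeta_d(t))$ with $\zeta_0\neq0$, such that:
\begin{enumerate}
\item $y_d(t)>0$, except at finitely many times in $(0,T)$;
\item between these times, $y(t)$ is the projection of a null bicharacteristic of $\cP$, along which $Z_j$ has symbol $i\zeta_j(t)$.
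\end{enumerate}
We also require the coordinate patch to contain the domain of influence of a neighbourhood of $y(0)$. The \emph{amplification} of the ray is $\Gamma=|\zeta_0(T)/\zeta_0(0)|$.
\end{definition}

In the interior, $|\zeta_0|=\sqrt{\kappa r}\,|\xi|$, where $\xi$ is the Euclidean spatial frequency. This is the frequency measured by the norms $\cH^{2k}$.

\begin{proposition}\label{p:ray}
The constants $c_1,c_2$ can be chosen so that, for every $K\ge1$ and all small $\eps$, the solution of Proposition \ref{p:gallery} carries a reflected ray with $\Gamma\geq e^{K/2}$.
\end{proposition}

The condition on the domain of influence holds because $T/\lambda\to0$. The remaining assertions are scale invariant, so we prove them in rescaled variables.

\subsection{Action-angle variables}
Take $y=(x'-\nabla_{x'}\Psi,r)$. By Proposition \ref{p:gallery}(b), up to errors which are $O(\eps^{4/3})$ in $C^1$, we have
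\[
D_ty'=0,\qquad\nabla\cdot v=0,\qquad g^{ab}:=\nabla y_a\cdot\nabla y_b=\delta_{ab}-2\partial_a\partial_b\Psi(t,y).
\]
With $\xi$ now dual to $y$, one family of null bicharacteristics is generated by
\[
H=D_ty'\cdot\xi'-\kappa(\nabla\cdot v)y_d\xi_d+(\kappa y_dg^{ab}\xi_a\xi_b)^{1/2}.
\]
By symmetry the set $y''=\xi''=0$ is invariant, and we restrict to it. For $\xi_1>0$, write
\[
y_1=X-R\sin\theta,\qquad y_d=R(1-\cos\theta),\qquad\xi_1=p,\qquad\xi_d=p\cot\tfrac\theta2 .
\]
Then $\xi\cdot dy=p\,dX+pR\,d\theta$, and
\[
y_d\xi_d=pR\sin\theta,\qquad y_d\xi_d^2=p^2R(1+\cos\theta),\qquad y_d|\xi|^2=2Rp^2 .
\]
It follows that $H=p\,G(t,X,\theta,R)$, where $G$ is smooth and $2\pi$-periodic in $\theta$. In particular, $G$ is smooth across $\theta\in2\pi\mathbb Z$, where the ray meets the boundary. Hamilton's equations become
\begin{equation}\label{ham}
\dot X=G-RG_R,\qquad\dot\theta=G_R,\qquad\dot R=RG_X-G_\theta,\qquad\dot p=-pG_X .
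\end{equation}
A solution with $\dot\theta>0$ which begins and ends in the interior is a reflected ray.

We next expand $G$ in the region where $X-\nu t$ is bounded, $R\approx1$ and $0\le t\leq T$. Constants in the error terms may depend on $K$. For $l\in S_j$,
\[
l\cdot y'-|l|^{1/2}t=l\cdot(y'-\nu te_1)+(\nu l_1-|l|^{1/2})t=\omega_j^2y_1-\omega_jt+O(\eps^\delta).
\]
So $\Psi$ and its derivatives agree with those of $\eps\re\sum_jc_je^{i\omega_j^2(y_1+iy_d)-i\omega_jt}$ up to $O(\eps^{1+\delta})$. We also have
\[
y_1+iy_d=X+iR-iRe^{-i\theta},\qquad\frac{(\xi_1+i\xi_d)^2}{|\xi|^2}=-e^{-i\theta}.
\]
Therefore $G=2\nu\sqrt R+\eps G_1+O_{C^1}(\eps^{1+\delta})$, where
\begin{equation}\label{G1}
G_1=-2\nu\sqrt R\,\re\sum_{j=1}^2c_j\omega_j^4e^{-\omega_j^2R}\sum_{n\geq1}\frac{(\omega_j^2R)^{n-1}}{(n-1)!}\,e^{i(\omega_j^2X-\omega_jt-n\theta)}.
\end{equation}

\subsection{The averaged system}
For $\eps=0$, the curve $R=1$, $X=\nu t$, $\theta=\pi+\nu t$ solves \eqref{ham}. Near it we use coordinates $(u,z,\rho)$ defined by
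\[
X=\nu t+\tfrac{u+z}2,\qquad\theta=\pi+\nu t+\tfrac{u-z}2,\qquad R=1+\rho .
\]
For bounded $u,z$ and $|\rho|\lesssim\sqrt\eps$, the equations \eqref{ham} read
\begin{equation}\label{ode}
\begin{aligned}
\dot u&=\eps G_1+O(\rho^2)+o(\eps),&\dot z&=\nu\rho+O(\eps),\\
\dot\rho&=2\eps\partial_zG_1+o(\eps),&\dot p/p&=-\eps(\partial_u+\partial_z)G_1+o(\eps),
\end{aligned}
\end{equation}
where $G_1$ is evaluated at $R=1$. By \eqref{reson}, $G_1$ is now $2\pi/\nu$-periodic in $t$. Its mean comes from the terms $n=m_j$ in \eqref{G1}, and equals
\[
g(u,z)=\re\sum_{j=1}^2C_je^{i(A_ju+B_jz)},\qquad A_j=\frac{\omega_j}{2\nu},\qquad B_j=(2\nu\omega_j-1)A_j .
\]
Here $C_j$ is a nonzero real multiple of $c_j$. We choose the $c_j$ so that
\begin{equation}\label{jet}
g=0,\qquad g_{zz}=1,\qquad g_z=0,\qquad g_u=-1\qquad\text{at }(0,0).
\end{equation}
The first two conditions determine $\re C_j$, since $B_1^2\neq B_2^2$. The last two determine $\im C_j$, since $B_1/A_1\neq B_2/A_2$.

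The oscillating terms in \eqref{ode} are removed by one step of averaging. From each of $u$, $\rho$ and $\log p$, subtract $\eps$ times the periodic primitive in $t$ of the mean zero part of its right side. These primitives are smooth functions of $(t,u,z)$, and $(\dot u,\dot z)=O(\sqrt\eps)$. So the new variables, for which we keep the same names, differ from the old by $O(\eps)$ and satisfy \eqref{ode} with $g$ in place of $G_1$.

\subsection{Proof of Proposition \ref{p:ray}}
Put $\tilde\rho=\rho\sqrt{\nu/2\eps}$. For a small $\mu>0$ depending only on $\kappa$, consider the box
\[
|u|\leq\mu^{3/2},\qquad|z-\tilde\rho|\leq\mu,\qquad|z+\tilde\rho|\leq\mu .
\]
In this box, \eqref{jet} gives
\begin{gather*}
\dot u=\eps\big(-u+O(\mu^2)+o(1)\big),\qquad\dot p/p=\eps\big(1+O(\mu)+o(1)\big),\\
\frac d{dt}(z\pm\tilde\rho)=\sqrt{2\nu\eps}\,\big(\pm(z\pm\tilde\rho)+O(\mu^{3/2})+o(1)\big).
\end{gather*}
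The constants in the terms $O(\cdot)$ depend only on $\kappa$. For small $\mu$, and then small $\eps$, the flow points strictly inward on the faces $|u|=\mu^{3/2}$ and $|z-\tilde\rho|=\mu$. It points strictly outward on the two faces $z+\tilde\rho=\pm\mu$.

Start trajectories on the segment $u=0$, $z=\tilde\rho\in[-\mu/2,\mu/2]$. If all of them left the box before time $T$, the exit face would depend continuously on the starting point. This is impossible, since the two endpoints leave through opposite faces. So some trajectory stays in the box on $[0,T]$.

Along it $\dot\theta=\nu+o(1)>0$. At $t=0$ and $t=T$ we have $\theta=\pi+O(\mu)$ modulo $2\pi$, so both ends are interior. Finally, $|\zeta_0|=(2\nu+o(1))p$, and $\log p$ increases by at least $\frac23\eps T\geq\frac23K$. Hence $\Gamma\geq e^{K/2}$. \qed

\section{Amplification of sound along a reflected ray}\label{s:sound}

\begin{proposition}\label{p:sound}
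Let $2k_0<2k\leq2k_0+1$. Let $U$ be a smooth irrotational solution on $[0,T]$, within $\delta_0/4$ of $\bar U$ in $C^1\times C^{1/2}$, which carries a reflected ray with amplification $\Gamma\geq1$. For every $\mathfrak c>0$ there are smooth irrotational solutions $U_h$ on $[0,T]$ such that $U_h\to U$ in $C^1\times C^{1/2}$ as $h\to0$, and
\[
\limsup_{h\to0}\|U_h(0)-U(0)\|_{\cH^{2k}}\leq\mathfrak c,\qquad\liminf_{h\to0}\|U_h(T)\|_{\cH^{2k}}\geq c\,\Gamma^{2k}\mathfrak c .
\]
The constant $c>0$ depends only on $\bar U$ and $k$.
\end{proposition}

In this section $\|\cdot\|$ is the norm of $L^2(r^\alpha dx)$, and implicit constants may depend on $U$ and on the ray.

\subsection{The linear packets}
Let $(x(t),\xi(t))$ be the interior part of the ray in Euclidean coordinates. Fix a small $\sigma>0$ and a nonzero $\chi_0\in C_c^\infty((-1,1)^d)$ with $|\chi_0|\le1$. Let
\[
\Xi=\{\xi\in\tfrac\pi\sigma\mathbb Z^d:\ |h\xi-\xi(0)|\leq\sigma\},\qquad\#\Xi\approx\sigma^{2d}h^{-d}.
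\]
For $g\in\ell^2(\Xi)$ of norm at most $1$, let $\psi$ solve \eqref{P} with
\[
\psi(0)=h(2\sigma)^{-d/2}\chi_0\Big(\frac{x-x(0)}\sigma\Big)\sum_{\xi\in\Xi}g_\xi e^{i\xi\cdot x},\qquad D_t\psi(0)=\frac{i\zeta_0(0)}h\psi(0).
\]
We put $(s,w)=(-D_t\psi,\nabla\psi)$. For $h\leq\sigma^2$, orthogonality gives
\begin{equation}\label{data}
\|(h\nabla-i\xi(0))^\beta\psi(0)\|\lesssim\sigma^{|\beta|}h,
\end{equation}
with constants independent of $\sigma$. The basic energy estimate for $\cP$ is
\begin{equation}\label{en}
\cN(f)(t)\lesssim\cN(f)(0)+\int_0^t\|\cP f\|\,dt',\qquad\cN(f)=\|f\|+\|D_tf\|+\|r^{1/2}\nabla f\| .
\end{equation}
Its local version shows that $\psi$ stays in the coordinate patch.

Let $\cV$ be the module over $C^\infty$ spanned by $Z_0,\dots,Z_d$. Let $\cE\subset\cV$ be spanned by $Z_0$ and the fields $y_d\partial_{y_i}$, $1\le i\le d$. Thus $\|Ef\|\lesssim\cN(f)$ for $E\in\cE$. In the coordinates $y$, writing $\partial_d=\partial_{y_d}$,
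\begin{equation}\label{Pform}
\cP=Z_0^2-|\nabla r|^2\cL+\sum_{0<j<d}E_jZ_j+Z',\qquad\cL=\kappa y_d\partial_d^2+\partial_d,
\end{equation}
where the $E_j$ are combinations of the $y_d\partial_{y_i}$, and $Z'\in\cV$.

The solution $\psi$ exists and is smooth up to the boundary, by the following standard argument. In Lagrangian coordinates, \eqref{P} is a symmetric equation in divergence form on a fixed weighted space. The variational theory \cite[Chapter 3]{LM} gives a solution with $\cN(\psi)<\infty$. As the data are supported in the interior, the same is true of all its time derivatives, and tangential derivatives are obtained by difference quotients. The natural boundary condition gives $\kappa\partial_df(y_d)=\int_0^1z^\alpha(\cL f)(zy_d)\,dz$. Combined with \eqref{Pform}, this yields the normal derivatives by induction.

Since $[\cL,y_d\partial_d]=\cL$ and $[\cL,f]=2\kappa(\partial_df)y_d\partial_d+(\cL f)$, it follows from \eqref{Pform} that for every $Z\in\cV$
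\begin{equation}\label{comm}
[\cP,Z]=f\cP+\sum_{j=0}^dE_jZ_j+Z'+f',\qquad E_j\in\cE,\quad Z'\in\cV,\quad f,f'\in C^\infty .
\end{equation}

\subsection{Localization on the ray}
\begin{lemma}\label{l:loc}
For $h\leq\sigma^2$ and $0\le t\leq T$, with constants independent of $\sigma$,
\begin{equation}\label{loc}
\|(y-y(t))s\|+\sum_{j=0}^d\|(hZ_j-i\zeta_j(t))s\|+\Big|\frac{\|s(t)\|^2}{\zeta_0(t)}-\frac{\|s(0)\|^2}{\zeta_0(0)}\Big|\lesssim\sigma .
\end{equation}
\end{lemma}

\begin{proof}
For $1\leq j\leq d$, consider the vector fields
\[
A_j=Z_j-\frac{\zeta_j(t)}{\zeta_0(t)}Z_0,\qquad A_{d+j}=(y_j-y_j(t))Z_0,\qquad A_*=\zeta_0(t)^{-1}Z_0 .
\]
Let $A$ be any one of them. Its symbol is constant along each interior piece of the ray, so the principal symbol of $[\cP,A]$ vanishes there.

Every element of $\cV$ is a combination of $Z_0,A_1,\dots,A_d$. We first substitute this for $Z_j$ in \eqref{comm}. In the resulting terms $EZ_0$ we commute the two factors, and then substitute for $E$. This gives
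\[
[\cP,A]=f\cP+\sum_{j=1}^dE_jA_j+f_0Z_0^2+Z'+f',\qquad E_j\in\cE .
\]
Evaluating symbols on the ray shows that $f_0(t,y(t))=0$, first at interior times and then at all times by continuity. Hence $f_0Z_0^2$ is a combination of the operators $Z_0A_{d+j}$, modulo $\cV$. We conclude that
\begin{equation}\label{PA}
\|\cP A\psi\|\lesssim\cN(\psi)+\sum_{j=1}^{2d}\cN(A_j\psi).
\end{equation}

Put $A_0=A_*-i/h$, so that $\cP A_0\psi=\cP A_*\psi$. At $t=0$ we have $\cN(A_j\psi)\lesssim\sigma/h$ for $0\leq j\leq2d$. This follows from \eqref{data}, the equation, and the relation $\zeta_0^2=\kappa r|\xi|^2$. Also $\cN(\psi)\lesssim1$. By \eqref{en}, \eqref{PA} and Gronwall's inequality,
\[
\sum_{j=0}^{2d}\cN(A_j\psi)+\|\cP A_*\psi\|\lesssim\sigma/h\qquad\text{on }[0,T].
\]
The bound for $D_tA_0\psi$ gives $\|(hD_t-i\zeta_0)s\|\lesssim\sigma$. The bounds for $D_tA_j\psi$, $j\geq1$, then give the rest of the first two terms in \eqref{loc}.

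For the last term, let $f=A_*\psi=-s/\zeta_0$. Since $1-\alpha\kappa=\kappa$, we have
\[
\frac d{dt}\im\int r^\alpha\bar fD_tf\,dx=\im\int r^\alpha\bar f\,\cP f\,dx=O(\sigma/h).
\]
On the other hand, $\im\int r^\alpha\bar fD_tf\,dx=h^{-1}\big(\|s\|^2/\zeta_0+O(\sigma)\big)$.
\end{proof}

\subsection{Pointwise bounds}
Sobolev embeddings are too weak to keep this packet in the linear regime, so we need a better pointwise bound. We fix $\sigma$, and write $\sr=|y_d|+h^2$.

\begin{lemma}\label{l:point}
Let $J\geq1$ and $\delta>0$. For small $h$, one can choose $g$ so that $\|s(0)\|\gtrsim1$, with a constant independent of $\sigma$, and
\begin{equation}\label{point}
|\nabla^jD_t^l\psi|\lesssim h^{1-j-l-\delta}\,\sr^{-\frac j2-\frac\alpha2-\frac14},\qquad1\leq j+l\leq J .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{comm} and induction, $\cP Z^\beta\psi$ is a sum of terms $EZ^{\beta'}\psi$ and $fZ^{\beta'}\psi$ with $E\in\cE$ and $|\beta'|\leq|\beta|$. Hence \eqref{en} gives $\cN(Z^\beta\psi)\lesssim h^{-|\beta|}$ for every $\beta$. We claim that, for all $j\geq1$ and all $\beta$,
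\begin{equation}\label{normal}
\|\partial_d^jZ^\beta\psi\|\lesssim h^{1-|\beta|-2j},\qquad\|y_d^{j/2}\partial_d^jZ^\beta\psi\|\lesssim h^{1-|\beta|-j}.
\end{equation}
The second bound with $j=1$ is the energy bound.

Let $f=Z^\beta\psi$. By \eqref{Pform}, $\cL f$ is a sum of terms $EZ^{\beta'}\psi$ and $Z^{\beta'}\psi$ with smooth coefficients and $|\beta'|\leq|\beta|+1$. If $j\geq0$ and \eqref{normal} holds at the orders $1,\dots,j$, it follows that
\[
\|\partial_d^j\cL f\|\lesssim h^{-1-|\beta|-2j},\qquad\|y_d^{j/2}\partial_d^j\cL f\|\lesssim h^{-1-|\beta|-j}.
\]
Now use the identity
\[
\partial_d^j\cL f=(\kappa y_d\partial_d+1+j\kappa)\partial_d^{j+1}f .
\]
In $L^2(y_d^\alpha dy)$, the operator in parentheses has real part $\frac12+j\kappa$. This gives the first bound in \eqref{normal} at order $j+1$. Next multiply the identity by $y_d^{j/2}$, and estimate $y_d^{j/2}\partial_d^{j+1}f$ by H\"older's inequality between the two bounds at order $j+1$. This gives the second bound at order $j+2$, and closes the induction.

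Combining \eqref{normal} with the bounds on $\cN(Z^\beta\psi)$, we obtain
\[
\|\sr^{j/2}\nabla^jZ^\beta D_t^l\psi\|\lesssim h^{1-j-l-|\beta|},\qquad j+l\geq1 .
\]
Apply Sobolev's inequality on boxes with tangential sides $h$ and normal side $h\sr^{1/2}$, keeping the weight on the boxes which touch the boundary. The result is \eqref{point} with $h^{-d/2}$ in place of $h^{-\delta}$, for every $g$ in the unit ball of $\ell^2(\Xi)$.

At each point, $\nabla^jD_t^l\psi$ is a linear functional of $g$, and we have just bounded its norm. Take $g_\xi=\pm(\#\Xi)^{-1/2}$ with independent signs. By Hoeffding's inequality, \eqref{point} holds at a given point with probability $1-O(h^\infty)$. It therefore holds on a net of spacing $h^C$ with the same probability, and then everywhere by the deterministic bounds on derivatives.

Finally, $\|s(0)\|^2$ is bounded above, and its expectation is bounded below, uniformly in $\sigma$. So $\|s(0)\|\gtrsim1$ with probability bounded away from zero.
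\end{proof}

\subsection{Proof of Proposition \ref{p:sound}}
Choose $\psi$ as in Lemma \ref{l:point}, with $J$ large. Extend it to $-h^2\leq y_d\leq0$ by its Taylor polynomial in $y_d$ of degree $J-4$. Then \eqref{point} remains true for the derivatives used below. On $-Ch^3\leq y_d\leq0$, the residual in \eqref{lin} is $O(h^{J-C'})$, with $C'$ independent of $J$. Put
\[
U^a=U+\mathfrak a\re\big(e^{i\vartheta}(s,w)\big),\qquad\mathfrak a=\frac{c_0\,\mathfrak c}{\|s(0)\|}\Big(\frac h{|\zeta_0(0)|}\Big)^{2k},
\]
where $\vartheta\in\{0,\pi/2\}$ is chosen below.

At $t=0$ the packet is interior, and its acoustic frequency is $\lambda_0=|\zeta_0(0)|/h$. By \eqref{data}, for small $\sigma$ and $h$, we have $\|(s,w)(0)\|_{\lambda_0}\leq C\|s(0)\|$ with $C$ independent of $U$. By Lemma \ref{l:spaces}(a), the required bound on the data holds for some $c_0=c_0(\bar U,k)$.

We apply Lemma \ref{l:stab} with $\lambda=1/h$. Note that $\mathfrak a\approx h^{2k}$ and $2k>2k_0\geq\alpha+4$. So \eqref{point} gives, for small $\delta$,
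\[
|\mathfrak as|\leq h^3,\qquad B(U^a-U)\lesssim h^{2k-\alpha-\frac72-\delta}\to0,
\]
and $U^a-U\to0$ in $C^1\times C^{1/2}$. It also gives $M\leq\lambda^C$, with $C$ independent of $N$.

Apart from negligible terms, the residual is quadratic in the packet. By \eqref{point},
\[
|w||\nabla s|+|s||\nabla w|+\sr^{1/2}|w||\nabla w|\lesssim h^{-1-2\delta}\,\sr^{-\alpha-\frac32}.
\]
The right side has norm $O(h^{-\alpha-3-2\delta})$ for any nearby weight. Since $\alpha+3=2k_0+1-d$, we may take
\[
\eta\approx h^{4(k-k_0)+d-2-2\delta}.
\]
The exponent is positive for small $\delta$, because $k>k_0$ and $d\geq2$. Hence $\eta_*\to0$ if $N$ is large. We obtain a smooth irrotational solution $U_h$ with $\|U_h-U^a\|_{\cH^{2k}}\to0$.

It remains to bound $U_h(T)$ from below. Let $r_*=r(T,x(T))$. Fix a cutoff $\chi$ as in Lemma \ref{l:spaces}(c), equal to $1$ near $x(T)$, and then take $\sigma$ small. By Lemma \ref{l:loc}, at time $T$,
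\[
\|(1-\chi)s\|+\|(h\nabla-i\xi(T))(\chi s)\|\lesssim\sigma,\qquad\|s(T)\|\geq\tfrac12\|s(0)\| .
\]
So at least half of the $L^2$ mass of $\chi s$ lies at frequencies above $|\xi(T)|/2h$. For fixed $\mu$ and small $h$, it follows that
\[
r_*^{k+\alpha/2}\|\Pi_\mu(\chi s)\|_{\dot H^{2k}}\geq c\,\Big(\frac{|\zeta_0(T)|}h\Big)^{2k}\|s(0)\|,
\]
with $c$ independent of $U$. Half of this bound holds for the real or for the imaginary part of $s$, and we choose $\vartheta$ accordingly.

Now apply Lemma \ref{l:spaces}(c) to $U_h(T)$. The fixed smooth state $U(T)$ contributes $o(1)$ as $\mu\to\infty$. The remainder $U_h-U^a$ contributes $o(1)$ as $h\to0$. The packet contributes at least $c\,\Gamma^{2k}\mathfrak c$. \qed

\section{Construction of the nested vortices}\label{s:vortex}

Consider a controlled solution which is invariant near the origin under the orthogonal group $O(d-1)$ acting on $x'$. The particle $x_*(t)$ which starts at the origin stays on the boundary and on the $x_d$ axis. At this particle, $\nabla r=g(t)e_d$ with $\frac12\leq g\leq2$. The velocity gradient and the differential of the flow map there are diagonal:
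\[
\Lambda=\operatorname{diag}(\Lambda_1,\dots,\Lambda_1,\Lambda_d),\qquad F=\operatorname{diag}(F_1,\dots,F_1,F_d),\qquad\dot F=\Lambda F .
\]
Along any trajectory, $r(t)/r(0)$ is the Jacobian of the flow raised to the power $-\kappa$. Our data will satisfy $r(0)=x_d$ near the origin, so
\begin{equation}\label{Fd}
gF_d=(F_1^{d-1}F_d)^{-\kappa},\qquad\text{and hence}\qquad F_d\approx F_1^{-(d-1)\kappa/(1+\kappa)}.
\end{equation}

\begin{proposition}\label{p:vortex}
Let $K>1$. There are smooth solutions $U$ on $[0,T_0]$, with this symmetry and with $r(0)=\bar r(0)$, such that $F_1(t_1)<1/K$ at some time $t_1\leq T_0$. They can be chosen so that $\|U(0)-\bar U_0\|_{\cH^{2k_0+1}}$ and $\sup_t\|U-\bar U\|_{C^1\times C^{1/2}}$ are arbitrarily small.
\end{proposition}

\subsection{A vortex in a linear strain}
Suppose that $F(t)$ is given, satisfies \eqref{Fd}, and has $1/K\leq F_1\leq1$. We look for a solution of
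\begin{equation}\label{anel}
\partial_tW+(\Lambda z\cdot\nabla)W+\Lambda W+\nabla S=0,\qquad W_d+\kappa z_d\nabla\cdot W=0 .
\end{equation}
Fix a nonzero $f\in C_c^\infty((1,2))$ with $f\geq0$. Fix also a nonzero radial $\varphi$ on $\R^{d-1}$ with $0\leq\hat\varphi\in C_c^\infty(\R^{d-1}\setminus\{0\})$. In the variable $y=F^{-1}z$, put
\[
W=F^{-1}\big(f(y_d)\varphi(y')e_d+\nabla_yq\big),\qquad S=-\partial_tq(t,y).
\]
The first equation in \eqref{anel} holds for any $q$. Let the tangential Fourier transform of $q$ be $\hat\varphi(\xi')Q(y_d)$. Then the second equation becomes
\[
-(y^{1/\kappa}Q')'+\beta^2y^{1/\kappa}Q=(y^{1/\kappa}f)',\qquad\beta=F_d|\xi'|/F_1,
\]
where we have written $y$ for $y_d$.

The homogeneous equation has the Bessel solutions $\mathsf I=y^{-\alpha/2}I_{\alpha/2}(\beta y)$ and $\mathsf K=y^{-\alpha/2}K_{\alpha/2}(\beta y)$. The first is entire, with $\mathsf I(0)>0$. The second decays exponentially, with $\mathsf K'<0$. Moreover, $y^{1/\kappa}(\mathsf I'\mathsf K-\mathsf I\mathsf K')=1$. We take
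\[
Q(y)=\int_0^\infty\mathsf I(\min(y,\tilde y))\,\mathsf K(\max(y,\tilde y))\,(\tilde y^{1/\kappa}f)'\,d\tilde y .
\]
For $y<1$ this is a multiple of $\mathsf I$. Thus $W$ and $S$ solve \eqref{anel} on $z_d\geq-1$, and decay rapidly there with all their derivatives. An integration by parts gives
\[
Q(0)=-\mathsf I(0)\int_0^\infty\mathsf K'y^{1/\kappa}f\,dy>0 .
\]
The parameter $\beta$ ranges over a compact subset of $(0,\infty)$ determined by $K$. Consequently,
\begin{equation}\label{sign}
\partial_1W_1(t,0)=-\frac{F_1^{-2}}{(2\pi)^{d-1}}\int\xi_1^2\hat\varphi(\xi')Q(0)\,d\xi'\leq-2c_K
\end{equation}
for some $c_K>0$ depending only on $K$. The Schwartz seminorms of $W(t)$ are also bounded in terms of $K$ alone, whereas those of $S$ involve $\dot F$. The profile $W(0,\cdot)$ does not depend on the strain.

\subsection{Proof of Proposition \ref{p:vortex}}
Let $a>0$ be small. Starting from $U^0=\bar U$, we construct symmetric solutions $U^j$ on $[0,T_0]$ which satisfy
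\begin{equation}\label{ind}
\Lambda_1^j(t)\leq-jc_Ka,\qquad\sup_tB(U^j)\leq\sup_tB(\bar U)+jC_Ka .
\end{equation}
We stop at the first index $J$ for which $F_1^J<1/K$ at some time. Since $F_1^j(T_0)\leq e^{-jc_KaT_0}$, we have
\begin{equation}\label{J}
Ja\leq a+\frac{\log K}{c_KT_0}.
\end{equation}
In particular, the bound on $B$ in \eqref{ind} is uniform in $a$ and $j$.

Suppose that $U^j$ has been constructed and that $1/K\leq F_1^j\leq1$. Let $W,S$ correspond to $F=F^j$. For a small $\ell>0$, put $z=(x-x_*(t))/\ell$ and
\[
U^a=U^j+a\chi(\ell^{1/4}z)\big(\ell^2\vartheta(t/\ell)S(t,z),\ \ell W(t,z)\big).
\]
Here $\chi$ is a radial bump function equal to $1$ near $0$. The function $\vartheta$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. We shall apply Lemma \ref{l:stab} with $\lambda=\ell^{-1/2}$. In what follows, terms $O(\cdot)$ and $o(1)$ refer to $\ell\to0$ with $a$ and $U^j$ fixed.

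On the support of the perturbation, the nearby domains lie in $z_d\geq-O(\ell^{1/2})$. Taylor expansion of $U^j$ at $x_*$ gives
\[
D_tz=\Lambda z+O(\ell|z|^2),\qquad r=g\ell z_d+O(\ell^2|z|^2).
\]
By \eqref{anel}, the linear terms of order $\ell$ in the residual cancel, except for $t\leq\ell$. What remains is
\[
E=(0,\ a^2\ell\,(W\cdot\nabla)W)+O\big((\ell^2+\ell\,\mathbf 1_{t\leq\ell})\langle z\rangle^{-\infty}\big).
\]
A rapidly decaying function of $z$ has norm $O(\ell^{k_0-1})$ in $L^2(r^\alpha)$, and norm $O(\ell^{k_0-1/2})$ in $L^2(r^{\alpha+1})$. Therefore
\[
\int\|E\|_\cH\,dt\leq\big(C(K)a^2+o(1)\big)\lambda^{-2k_0-1},\qquad\|U^a\|_{\cH^{2N}}\leq\big(C(K)a+o(1)\big)\lambda^{2N-2k_0-1}.
\]
In addition, $B(U^a)\leq B(U^j)+\frac12C_Ka+o(1)$ if $C_K$ is chosen large in terms of $K$. Finally, $U^a-U^j=o(1)$ in $C^1\times C^{1/2}$.

Thus Lemma \ref{l:stab} applies with $M=1$, $\eta\approx_Ka^2$, and a constant $b$ independent of $a$ and $j$. It gives a symmetric solution $U^{j+1}$ with
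\[
B(U^{j+1}-U^a)\leq C(K,b)a^{3/2},\qquad|r^{j+1}-r^j|=O(\ell^{3/2}).
\]
The second bound shows that the particle $x_*$ moves by $o(\ell)$. So \eqref{sign} gives
\[
\Lambda_1^{j+1}\leq\Lambda_1^j-2c_Ka+C(K,b)a^{3/2}+o(1).
\]
If $a$ is small in terms of $K$ and $b$, and then $\ell=\ell_{j+1}$ is small, \eqref{ind} follows for $j+1$. We also take $\ell_{j+1}\leq\ell_j/4$, and so small that the increments in $C^1\times C^{1/2}$ have an arbitrarily small sum.

The data $U^J(0)-\bar U_0$ are a sum of $J$ velocity perturbations $V_j$. They satisfy $\|V_j\|_{\lambda_j}\lesssim a\lambda_j^{-2k_0-1}$, where $\lambda_j=\ell_j^{-1/2}$. By Lemma \ref{l:spaces}(a) and \eqref{J},
\[
\|U^J(0)-\bar U_0\|_{\cH^{2k_0+1}}\lesssim a\sqrt J\leq C(K,T_0)\sqrt a .
\]
This tends to zero with $a$. \qed

\section{Proof of Theorems \ref{t:rot} and \ref{t:irr}}\label{s:proofs}

Fix $U_0$ and a large $L$. It suffices to find a smooth solution whose data are within $1/L$ of $U_0$, and whose $\cH^{2k}$ norm exceeds $L$ at some time before $1/L$. By Lemma \ref{l:flat}, we choose $\bar U_0$ within $\mathfrak c:=1/(4L)$ of $U_0$ in $\cH^{2k}$, and we take $T_0<1/L$. This fixes the reference solution. Below, $c$ denotes positive constants which depend only on $\bar U$ and $k$.

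\begin{proof}[Proof of Theorem \ref{t:irr}]
Choose $K$ so that $c\,e^{kK}\mathfrak c>L$, where $c$ is the constant in Proposition \ref{p:sound}. For small $\eps$, Propositions \ref{p:gallery} and \ref{p:ray} give an irrotational solution $U$ on an interval of length $T/\lambda\approx K\eps^\delta<T_0$. Its data are within $\mathfrak c$ of $\bar U_0$, and it carries a reflected ray with $\Gamma^{2k}\geq e^{kK}$.

Proposition \ref{p:sound} then gives irrotational solutions $U_h$. For small $h$, their data are within $4\mathfrak c$ of $U_0$, and $\|U_h(T/\lambda)\|_{\cH^{2k}}>L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rot}]
Let $U$ and $t_1$ be given by Proposition \ref{p:vortex}, with data within $\mathfrak c$ of $\bar U_0$ and with $K$ to be chosen. We add a short vorticity wave.

Let $D_t\varphi=0$ with $\varphi(0)=x_1$. Let $b$ solve
\[
D_tb+(b\cdot\nabla)v+\varpi\nabla\varphi=0,\qquad\varpi=-\frac{2\nabla\varphi\cdot(b\cdot\nabla)v}{|\nabla\varphi|^2},\qquad b(0)=\chi e_d .
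\]
Here $\chi$ is a bump function on an interior ball close to the origin, whose radius is much smaller than its distance to the boundary. The equation for $b$ preserves the relation $b\cdot\nabla\varphi=0$. Put
\[
s=\re\big(-ih\varpi e^{i\varphi/h}\big),\qquad w=\re\big((b+hb_1)e^{i\varphi/h}\big),\qquad b_1=\frac{i(b\cdot\nabla r+\kappa r\nabla\cdot b)}{\kappa r|\nabla\varphi|^2}\nabla\varphi .
\]
Then $(s,w)$ is supported in the interior and solves \eqref{lin} up to $O(h)$.

Let $U^a=U+\mathfrak a(s,w)$ with $\mathfrak a=\mathfrak a_0h^{2k}$, where $\mathfrak a_0$ is a constant. The residual is $O(h^{2k+1}+h^{4k-1})=O(h^{2k+1})$, and $B(U^a-U)\to0$. So Lemma \ref{l:stab} applies with
\[
\lambda=1/h,\qquad\eta=O(h^{2k-2k_0}),\qquad M=O(1/h),
\]
once $N$ is large. It gives smooth solutions $U_h$ on $[0,t_1]$ with $\|U_h-U^a\|_{\cH^{2k}}\to0$.

Define
\[
I(t)^2=\int r^{2k}|\nabla\varphi|^{4k}|b|^2\,r^{1/\kappa}dx .
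\]
The weight $r$ is comparable to a constant on the support of $b(t)$. So Lemma \ref{l:spaces}(a) and (c) give, as $h\to0$,
\[
\limsup\|U_h(0)-U(0)\|_{\cH^{2k}}\leq c^{-1}\mathfrak a_0I(0),\qquad\liminf\|U_h(t_1)\|_{\cH^{2k}}\geq c\,\mathfrak a_0I(t_1).
\]

The measure $r^{1/\kappa}dx$ is transported by the flow. Let the ball approach the origin. By continuous dependence for the equations along trajectories, uniformly on the ball,
\[
\frac{r(t_1)}{r(0)}\to gF_d,\qquad|\nabla\varphi(t_1)|\to F_1^{-1},\qquad\frac{|b(t_1)|}{|b(0)|}\to F_d^{-1}.
\]
We have $k>1$, and $F_d\gtrsim1$ by \eqref{Fd}. So for a ball close enough to the origin,
\[
\frac{I(t_1)}{I(0)}\geq c\,F_d^{k-1}F_1^{-2k}\geq c\,K^{2k}.
\]
Choose $\mathfrak a_0$ so that the perturbation of the data has norm at most $\mathfrak c$. Then $\liminf\|U_h(t_1)\|_{\cH^{2k}}\geq cK^{2k}\mathfrak c$, which exceeds $L$ if $K$ was chosen large enough.
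\end{proof}

\end{document}
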